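\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Failure of backward uniqueness for the porous medium equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents{}

\begin{abstract}
We show that, for every exponent $m>1$ and in every dimension, two different non-negative solutions of the Porous Medium Equation (PME) with smooth compactly supported data can coincide after a finite time. In fact, all data of unit mass in a given ball can be led to one and the same state by adding an arbitrarily small mass outside the ball. The proof combines a gradient estimate with an observability inequality on the free boundary for the Kolmogorov equation of the associated diffusion.
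\end{abstract}

\section{Introduction}

This paper concerns non-negative solutions of
\begin{equation}
\frac{\partial u}{\partial t}=\Delta u^{m}\quad\text{on }(0,\infty)\times\R^{n},\qquad u(0,\cdot)=u_{0}.\label{pme}
\end{equation}
This is the heat equation if $m=1$, the fast diffusion equation (FDE) if $m<1$, and the porous medium equation (PME) if $m>1$. Every non-negative $u_0\in L^1(\R^n)$ generates a unique solution $u(t)=S_tu_0$. When $m>1$, compactly supported data give compactly supported solutions, and a free boundary separates the set where $u>0$ from the vacuum. We refer to \cite{V} for the general theory.

The smoothing properties of $S_t$ can be expressed by gradient estimates. Hu, Qian and Zhang \cite{HQZ} studied \eqref{pme} through the diffusion with generator $mu^{m-1}\Delta$. For bounded positive solutions, their martingale method gives
\begin{equation}
|\nabla u^{\nu}|^{2}(t,x)\le C\,\|u_0\|_\infty^{2\nu+1-m}\,t^{-1}\label{grad}
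\end{equation}
with explicit $\nu>0$ and $C$, provided $(n-1)(m-1)^2<1$. Estimates of this kind go back to B\'enilan; see David and Santambrogio \cite{DS}. Sun and Yang \cite{SY} recently proved \eqref{grad}, with some $\nu(m,n)$, for all $m>0$, $m\neq1$. In particular solutions of PME are H\"older continuous, as was first shown by Caffarelli and Friedman \cite{CF}.

These estimates bound the present state in terms of the past. We consider the converse question: does $S_Tu_0$ determine $u_0$, or does the smoothing destroy information? For the heat equation $S_T$ is injective. The same holds for uniformly parabolic equations with Lipschitz coefficients, by Lions and Malgrange \cite{LM}, while Miller \cite{KM} gave a linear counterexample with H\"older coefficients. For FDE with $m<\frac{n-2}{n}$, injectivity fails because solutions can become extinct. Solutions of PME conserve their mass, so this mechanism is absent. The linear theory does not apply to them either, since the equation degenerates along a moving free boundary. To our knowledge the question has not been settled for any $m>1$.

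We show that backward uniqueness fails for PME, and in a strong form. Let $B_R$ be the ball of radius $R$ centered at the origin.

\begin{thm}\label{main}
Let $m>1$, $n\ge1$, $R>0$ and $\epsilon>0$. For every sufficiently large $T$ there is a function $U\in C_c(\R^n)$ with the following property. For every non-negative $u_0\in L^1(\R^n)$ of mass one which vanishes outside $B_R$, there is a non-negative $g\in C_c^\infty(\R^n\setminus\overline{B_R})$ such that
\[
\|g\|_1+\|g\|_\infty\le\epsilon\qquad\text{and}\qquad S_T(u_0+g)=U.
\]
Moreover, $U^{m-1}$ is the positive part of a strictly concave $C^2$ function.
\end{thm}

The state $U$ does not depend on $u_0$. It is therefore compatible with every initial distribution of a unit mass in $B_R$. The last assertion shows that concavity and non-degeneracy of the final pressure do not restore uniqueness. By scaling, the size of $T$ plays no role in the failure of injectivity.

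\begin{cor}\label{cor}
Let $m>1$, $n\ge1$ and $T>0$. There are non-negative $f_1\ne f_2$ in $C_c^\infty(\R^n)$ such that $S_tf_1=S_tf_2$ for all $t\ge T$. The functions $f_1$ which occur in such pairs are dense in the non-negative cone of $L^1(\R^n)$. Backward uniqueness also fails for the homogeneous Dirichlet and Neumann problems in every smooth bounded domain.
\end{cor}

The function $g$ consists of infinitely many thin layers of very low density. They hardly move until the free boundary reaches them, and then they act on the solution like a boundary control.

The closest earlier work known to us is in control theory. Null controllability of parabolic equations in general domains is due to Lebeau and Robbiano \cite{LR} and Fursikov and Imanuvilov \cite{FI}. For one-dimensional PME with an external control, see Coron, D\'iaz, Drici and Mingazzini \cite{CDDM} and, near the source-type solution, Geshkovski \cite{G}. From this field we borrow Carleman estimates, the duality between control and observation, the telescoping argument of \cite{LMi,PW}, and the use of a superlinear iteration on shrinking time intervals, as in \cite{ACU}. The new ingredients are an observability inequality from the free boundary itself, and the replacement of the control by non-negative initial data for the unforced equation.

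Section 2 explains the idea on the heat equation. Section 3 contains the estimates for one layer, followed by the proofs of Theorem \ref{main} and Corollary \ref{cor}.

\section{Merging solutions of the heat equation}

This section is only an illustration and is not used in the proofs. Let $u$ and $\bar u$ solve the heat equation in $(0,h)\times B_1$ with incoming boundary fluxes $f$ and $\bar f$. Let $\psi_t+\Delta\psi=0$ with zero Neumann data, so that $\psi$ is a martingale along reflected Brownian motion. The difference $w=u-\bar u$ satisfies
\[
\int_{B_1} w(h)\psi(h)=\int_{B_1}w(0)\psi(0)+\int_0^h\!\!\int_{\partial B_1}(f-\bar f)\psi .
\]
Null controllability by bounded fluxes is equivalent to the inequality
\begin{equation}
\|\psi(0)\|_{L^2(B_1)}\le C(h)\int_0^h\!\!\int_{\partial B_1}|\psi|.\label{heatobs}
\end{equation}
If $\|w(0)\|_2\le\varepsilon$, then \eqref{heatobs} and the Hahn--Banach theorem give a function $\xi$ with $|\xi|\le\eta:=C(h)\varepsilon$ such that $f-\bar f=\xi$ implies $w(h)=0$. We may take $\bar f=\eta$ and $f=\eta+\xi$. Both fluxes are then non-negative, and $\bar f$ does not depend on $u$.

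For PME, a non-negative flux through the free boundary can be stored in advance, as mass lying in the vacuum. The stored mass does diffuse a little, and the equation is not linear, so the difference is not removed exactly. Both errors, however, are of higher order in $\eta$. We remove them with a second and much lighter layer, and continue in this way on time intervals of summable length.

\section{Merging non-negative solutions to PME}

From now on $m>1$, $\mu=m-1$ and $\beta=1/(n\mu+2)$. Positive constants $c,C$ depend only on $m$ and $n$, and $C_k$ may also depend on $k$. The pressure $v=\frac m\mu u^\mu$ satisfies
\begin{equation}
v_t=\mu v\Delta v+|\nabla v|^2\quad\text{where }v>0.\label{pressure}
\end{equation}
The source-type solution $\cU$ of mass one has pressure $(V_*)_+$, where
\[
V_*(t,x)=c_*t^{2\beta-1}-\frac{\beta|x|^2}{2t}
\]
for a suitable $c_*>0$.

We use the following standard facts from \cite{V}. The semigroup $S_t$ preserves order and mass and is a contraction in $L^1$. For $t>0$ solutions are continuous, they are smooth where positive, and their positivity sets increase with $t$. The sum of two solutions is a solution as long as their supports are disjoint. If the mass is at most $2$, then $v\le Ct^{2\beta-1}$. By \eqref{grad} and approximation, such solutions are H\"older continuous in $x$, uniformly for $t$ bounded away from $0$.

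We also need finite propagation in the following form:
\begin{equation}
\left.\begin{array}{l}
v\le\lambda\text{ on }[t',t'']\times\overline{B_\rho(x)},\\
v(t',\cdot)=0\text{ on }B_\rho(x),\\
\rho^2\ge(8+4n\mu)\lambda(t''-t')
\end{array}\right\}\quad\Longrightarrow\quad v(t'',x)=0.\label{fp}
\end{equation}
This follows by comparison with the pressure $|y-x|^2/[(4+2n\mu)(2t''-t'-t)]$. Applying \eqref{fp} on dyadic time intervals, first for bounded data, we find for solutions of mass at most $2$ that
\begin{equation}
\supp u(0)\subset\overline{B_r}\quad\Longrightarrow\quad\supp u(t)\subset\overline{B_{r+Ct^\beta}}.\label{growth}
\end{equation}

Finally, we use the following regularity theorem.

\begin{thm}[Kienzler, Koch and V\'azquez {\cite[Theorem 1]{KKV}}]\label{kkv}
There is $\delta_0>0$ with the following property. Let $v$ be the pressure of a solution for which $(0,0)$ is a free boundary point. Suppose that $\delta\le\delta_0$ and
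\[
(x_n+t-\delta)_+\le v\le(x_n+t+\delta)_+\quad\text{on }[-1,0]\times B_1.
\]
Then in $(-\frac12,0]\times B_{1/2}$ the free boundary is a uniformly smooth hypersurface and $v$ is smooth up to it. In the positivity set there, the derivatives of $v-x_n-t$ of order $k\ge1$ are bounded by $C_k\delta$.
\end{thm}

\subsection{Local estimates}

\subsubsection{Solutions close to the source-type solution}

Let $K\ge3$ be an integer depending only on $m$ and $n$, which will be fixed after Proposition \ref{obs}. For $t_0\in[\frac12,\frac32]$, let $\cR(t_0,\kappa)$ be the set of solutions of \eqref{pme} of mass at most $1+\kappa$ whose pressure on $[t_0,2]\times\R^n$ equals $V_+$ for some smooth function $V$ with
\[
\|V-V_*\|_{C^K([t_0,2]\times\R^n)}\le\kappa .
\]
We write $\Omega(t)=\{V(t,\cdot)>0\}$ and $D=\{(t,x):t_0<t<2,\ x\in\Omega(t)\}$.

Fix $\kappa_0\in(0,1)$, independent of $K$, so small that the following holds when $\kappa\le\kappa_0$. The function $V(t,\cdot)$ is uniformly concave, $B_c\subset\Omega(t)\subset B_{R_0}$ for a fixed $R_0$, and
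\[
V_t\ge c,\qquad -x\cdot\nabla V\ge c\qquad\text{where }|V|\le c .
\]
The free boundary then moves with speed between $c$ and $C$. In particular, the time $\vartheta(x)$ at which it reaches $x$ is a Lipschitz function of $x$, and
\begin{equation}
\dist\big(\Omega(t),\R^n\setminus\Omega(t')\big)\ge c(t'-t)\quad\text{for }t<t'.\label{speed}
\end{equation}

All solutions in Sections 3.1 and 3.2.1 have mass at most $2$ and data supported in $\overline{B_{R_0}}$. By \eqref{growth}, there is a fixed ball $B$ such that their supports stay in $\frac12B$ for $t\le2$. Put
\[
\|w\|_{-1}=\sup\Big\{\int w\varphi:\ \varphi\in H_0^1(B),\ \|\nabla\varphi\|_2\le1\Big\}.
\]
Testing the difference of two equations with $(-\Delta)^{-1}(u-\bar u)$ gives the classical identity
\begin{equation}
\|(u-\bar u)(t'')\|_{-1}^2+2\int_{t'}^{t''}\!\!\int(u^m-\bar u^m)(u-\bar u)=\|(u-\bar u)(t')\|_{-1}^2.\label{contr}
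\end{equation}
Interpolation with the H\"older bound shows that the corresponding pressures satisfy
\begin{equation}
\|(v-\bar v)(t)\|_\infty\le C\|(u-\bar u)(t)\|_{-1}^{\,c},\qquad \tfrac12\le t\le2.\label{holder}
\end{equation}

The first lemma says that a small perturbation returns to the class $\cR$ soon after the free boundary has passed over it.

\begin{lem}\label{stab}
Let $h>0$ be small, $t_0\in[\frac12,1]$ and $\kappa+h\le\kappa_0$. Let $b\in\cR(t_0,\kappa)$, or $b=\cU$ and $\kappa=0$, with associated $V$ and $\Omega(t)$. Let $u$ be a solution of mass at most $1+\kappa+h$ with pressure $v$. If
\[
|v-V_+|\le e^{-1/h}\ \text{ on }[t_0,2]\times\R^n,\qquad \supp u(t_0)\subset\Omega(t_0+3h),
\]
then $u\in\cR(t_0+4h,\kappa+h)$.
\end{lem}

\begin{proof}
Let $t\ge t_0+3h$. Outside $\Omega(t)$ we have $v(t_0,\cdot)=0$, and $v\le e^{-1/h}$ during $[t_0,t]$. By \eqref{fp}, $v(t,\cdot)$ vanishes at distance greater than $Ce^{-1/(2h)}$ from $\Omega(t)$. Hence, with $\rho=Ce^{-1/(2h)}$,
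\begin{equation}
(V-\rho)_+\le v\le(V+\rho)_+\quad\text{for }t\in[t_0+3h,2].\label{sandwich}
\end{equation}

Let $(t,x)$ be a free boundary point of $v$ with $t\ge t_0+4h$, and put $\xi=\nabla V(t,x)$. By \eqref{sandwich} and \eqref{pressure} we have $|V(t,x)|\le\rho$ and $V_t(t,x)=|\xi|^2+O(\rho)$. By Taylor's formula, the pressure
\[
(s,y)\mapsto\frac{v(t+hs,\,x+h|\xi|y)}{h|\xi|^2}
\]
satisfies, after a rotation, the hypothesis of Theorem \ref{kkv} with $\delta=Ch$. This bounds the derivatives of $v$ at all points of its positivity set where $V\le ch$. At a point where $V\ge ch$, the function $v$ is comparable to its value there on a backward cylinder of radius $c'h$ and duration $c'h^2/V$. Interior estimates for uniformly parabolic equations apply on that cylinder. Altogether, the derivatives of $v$ of order $k$ are at most $C_kh^{-2k}$ in
\[
D'=\{v>0\}\cap\{t_0+4h<t<2\}.
\]

After dilation by $1/h$, the set $D'$ is a Lipschitz domain with uniform constants. Stein's extension operator \cite[Chapter VI]{St} is bounded on all the spaces $W^{k,\infty}$, $k\ge0$, of such a domain. It extends $(v-V)|_{D'}$ to a smooth function $E$ with $\|E\|_\infty\le C\rho$ and $\|E\|_{C^{2K}}\le Ch^{-6K}$. By interpolation,
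\[
\|E\|_{C^K}\le C\rho^{1/2}h^{-3K}\le h .
\]
Thus $V+E$ is concave in $x$. At each time its positivity set is connected, contains that of $v$, and does not meet the boundary of the latter. So the two sets agree and $v=(V+E)_+$.
\end{proof}

\subsubsection{From PME to the Kolmogorov equation}

Fix $t_0\in[\frac12,1]$ and $b\in\cR(t_0,\kappa_0)$, and set
\[
a=\mu V,\qquad P=\partial_t+a\Delta\quad\text{in }D.
\]
Since $a_+=mb^{m-1}$, this is the backward Kolmogorov operator of
\[
dX_t=\sqrt{2m}\,b^{(m-1)/2}(t,X_t)\,dW_t,
\]
which is the equation used in \cite{HQZ} with the time of $b$ running forward. We write $\|\psi\|_t=\sup_{\Omega(t)}|\psi(t,\cdot)|$.

The next lemma belongs to the linear theory developed by Daskalopoulos and Hamilton \cite{DH} and Koch \cite{K}. We prove the form that we need.

\begin{lem}\label{lin}
For every $k$ there are $l$ and $C_k$, the latter depending on a bound for $l$ derivatives of $V$, such that the following statements hold.

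\textup{(a)} For $F\in C_c^\infty((t_0,\frac32)\times\R^n)$ there is a unique $\psi\in C^\infty(\overline D)$ with $P\psi=F$ and $\psi=0$ for $t\ge\frac32$. It satisfies $\|\psi\|_{C^k}\le C_k\|F\|_{C^l}$.

\textup{(b)} If $\psi\in C^\infty(\overline D)$ and $P\psi=0$ for $t\in[t',t'+h]$, then $\|\psi\|_t$ is non-decreasing on this interval, and
\[
\|\psi\|_{C^k(\overline D\cap\{t'\le t\le t'+h/2\})}\le C_kh^{-l}\|\psi\|_{t'+h}.
\]
\end{lem}

\begin{proof}
Put $\Omega=\Omega(t_0)$, $z=V(t_0,\cdot)$ and $\sigma=\frac1\mu-1>-1$. By \eqref{pressure}, the flow of $-\nabla V$ maps $\overline\Omega$ onto $\overline{\Omega(t)}$, and along this flow $V/z$ is smooth and positive. We have
\[
P=(\partial_t-\nabla V\cdot\nabla)+\mu V^{-\sigma}\dv(V^{\sigma+1}\nabla\,\cdot\,).
\]
In the coordinates of the flow, $P\psi=F$ therefore becomes
\begin{equation}
\gamma\psi_t+z^{-\sigma}\dv(z^{\sigma+1}G\nabla\psi)=\gamma F\quad\text{in }(t_0,2)\times\Omega,\label{lagr}
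\end{equation}
where the function $\gamma$ and the symmetric matrix $G$ are smooth and uniformly positive.

Let $H=L^2(\Omega,z^\sigma dx)$. Let $\mathcal W$ be the completion of $C^\infty(\overline\Omega)$ for the norm $(\|\psi\|_H^2+\int z^{\sigma+1}|\nabla\psi|^2)^{1/2}$, so that $\mathcal W\subset H\subset\mathcal W'$. The Galerkin method gives a unique weak solution of \eqref{lagr} vanishing for $t\ge\frac32$, with test functions in $\mathcal W$.

We call $\partial_t$, and the smooth vector fields on $\overline\Omega$ tangent to $\partial\Omega$, conormal derivatives. Fix finitely many generators. Let $|\psi|_{j,\mathcal W}$ be the sum of the $L^2_t(\mathcal W)$ norms of the conormal derivatives of $\psi$ of order at most $j$, and define $|\psi|_{j,\mathcal W'}$ likewise. Then
\begin{equation}
|\psi|_{j,\mathcal W}+|\psi_t|_{j,\mathcal W'}\le C_j|F|_{j,\mathcal W'}.\label{conormal}
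\end{equation}
For $j=0$ this is the energy estimate. Time translations and the flows of tangent fields preserve the form of \eqref{lagr}, and the new $\gamma$ and $G$ depend smoothly on the flow parameter. So \eqref{conormal} follows for every $j$ by difference quotients.

Near $\partial\Omega$ we use the coordinates $z$ and $\theta=x/|x|$. Sobolev's inequality in the variables $(t,\log z,\theta)$ shows that all conormal derivatives of $\psi$ are $O(z^{-(\sigma+1)/2})$. Equation \eqref{lagr} reads $\partial_z(z^{\sigma+1}J)=z^\sigma F_1$. Here $J$ is a smooth positive multiple of $\psi_z$ plus a smooth combination of $\theta$-derivatives of $\psi$, and $F_1$ is a smooth combination of $F$ and conormal derivatives of $\psi$. Test functions need not vanish on $\partial\Omega$, so $z^{\sigma+1}J$ has trace zero there. Hence
\[
J(t,z,\theta)=\int_0^1s^\sigma F_1(t,sz,\theta)\,ds .
\]
If $0\le r<\sigma+1$ and all conormal derivatives of $\psi$ are $O(z^{-r})$, this formula gives the same bound for those of $\psi_z$. Integration in $z$ then replaces $r$ by $(r-\frac12)_+$. After finitely many steps all conormal derivatives are bounded. Differentiating the formula in $z$, we find by induction that all derivatives of $\psi$ are bounded. Each bound uses \eqref{conormal} for finitely many $j$ only. This proves existence and the estimate in (a).

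Suppose that $P\psi=0$. At a maximum of $\psi(t,\cdot)$ over $\overline{\Omega(t)}$ we have $\psi_t-\nabla V\cdot\nabla\psi\ge0$. At a boundary maximum this holds because $\psi_t=0$ and $\nabla V$ points inward. So the maximum does not decrease. Applying this to $\pm\psi$ gives the monotonicity in (b) and uniqueness in (a).

Finally, tangent fields map $\mathcal W$ boundedly into $\mathcal W'$. This is clear for $z\partial_z$. For $\partial_\theta$ it follows from the identity
\[
(\sigma+1)\int z^\sigma\psi_\theta\varphi\,dz\,d\theta=\int z^{\sigma+1}(\psi_z\varphi_\theta-\psi_\theta\varphi_z)\,dz\,d\theta,
\]
valid for $\varphi$ supported in a boundary chart. Thus \eqref{conormal} implies $|\psi|_{j+1,\mathcal W'}\le C_j|F|_{j,\mathcal W'}$. Apply this on $[t',t'+h]$ to $\chi(t)\psi$, for which $F=\chi'\psi$, with nested cut-off functions $\chi$ vanishing near $t'+h$. Each application gains one conormal derivative at the cost of a power of $h$. The preceding argument then gives the estimate in (b).
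\end{proof}

We extend the solution in (a) to $[t_0,2]\times\R^n$ by
\begin{equation}
\psi(t,x)=\int_t^2\big(1_D\,a\Delta\psi-F\big)(s,x)\,ds.\label{ext}
\end{equation}
Since $a=0$ on the free boundary and $\vartheta$ is Lipschitz, $\nabla\psi$ is Lipschitz in $x$. By Lemma \ref{lin}(a) with $k=4$, there is $k_1=k_1(m,n)$ such that
\begin{equation}
\psi_t+mb^{m-1}\Delta\psi=F,\qquad \sup_t\|\psi(t)\|_{W^{2,\infty}(\R^n)}\le C\|F\|_{C^{k_1}}.\label{w2}
\end{equation}

\subsubsection{Fundamental decomposition}

Our aim is the analogue of \eqref{heatobs} for $P$. For a weight $\Phi$ and $\psi\in C_c^\infty(D)$, put
\[
f=e^\Phi\psi,\qquad Y=-2a\nabla\Phi,\qquad Q=a|\nabla\Phi|^2.
\]
We split $e^\Phi P\psi=\mathsf Sf+\mathsf Af+\mathsf Ef$ into a symmetric part, an antisymmetric part and an error:
\begin{gather*}
\mathsf Sf=\dv(a\nabla f)+Qf,\qquad \mathsf Af=f_t+Y\cdot\nabla f+\tfrac12(\dv Y)f,\\
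\mathsf Ef=-\Phi_tf-\nabla a\cdot(\nabla f-f\nabla\Phi).
\end{gather*}
Integration by parts gives
\begin{align}
2\iint\mathsf Sf\,\mathsf Af=\iint\Big[&(a_t+Y\cdot\nabla a)|\nabla f|^2-2a\sum_{i,j}\partial_iY_j\,\partial_if\,\partial_jf\nonumber\\
&-af\,\nabla f\cdot\nabla\dv Y-(Q_t+Y\cdot\nabla Q)f^2\Big].\label{comm}
\end{align}

\begin{lem}\label{carl}
There are $a_1\in(0,\frac1{32})$, a positive integer $\alpha$ and $\Lambda>0$, depending only on $m,n$ and not on $K$, with the following property. Let $0<h\le1$, let $\phi(t)$ be smooth with $|\phi'|\le M/h$, and let $\tau\ge C(M)h^{-2}$. Then
\begin{equation}
\iint e^{2\Phi}(\psi^2+|\nabla\psi|^2)\le C\iint e^{2\Phi}|P\psi|^2\label{carleman}
\end{equation}
for $\psi\in C_c^\infty(D)$ in each of the following cases:

\textup{(i)} $\Phi=-\alpha\log a-4\tau a^{1/4}-\tau\phi(t)$ and $\supp\psi\subset\{a\le32a_1\}$;

\textup{(ii)} $\Phi=\tau e^{\Lambda x_1}-\tau\phi(t)$ and $\supp\psi\subset\{a\ge a_1/2\}$.
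\end{lem}

\begin{proof}
(i) Put $q(a)=\alpha+\tau a^{1/4}$. Then $Y=2q\nabla a$, $Q=q^2|\nabla a|^2/a$ and $0\le aq'\le q/4$. The sum of the first two terms in \eqref{comm} is at least
\[
\big(q|\nabla a|^2-Caq-C\big)|\nabla f|^2 .
\]
Since $-(q^2/a)'\ge q^2/(2a^2)$, we also have
\[
-(Q_t+Y\cdot\nabla Q)\ge\frac{q^3}{a^2}\Big(|\nabla a|^4-Ca-\frac Cq\Big),\qquad a|\nabla\dv Y|\le\frac{Cq}a .
\]
Near the free boundary $|\nabla a|\ge c$, and $q\ge\alpha$ everywhere. For $a_1$ small and $\alpha$ large it follows that
\[
2\iint\mathsf Sf\,\mathsf Af\ge c\iint\Big(q|\nabla f|^2+\frac{q^3}{a^2}f^2\Big).
\]
On the other hand,
\[
|\mathsf Ef|^2\le C\Big(|\nabla f|^2+\frac{q^2}{a^2}f^2+\frac{M^2\tau^2}{h^2}f^2\Big).
\]
Since $q^3/a^2\ge\tau^3$, this error is absorbed when $\alpha$ and $\tau h^2$ are large. As $|\nabla\Phi|\le Cq/a$, we obtain \eqref{carleman}.

(ii) This is the classical interior estimate. Put $\zeta=\tau\Lambda e^{\Lambda x_1}$, so that $Y=-2a\zeta e_1$ and $Q=a\zeta^2$. If $\zeta\ge\Lambda^2\ge1$ on $B$, then \eqref{comm} gives
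\[
2\iint\mathsf Sf\,\mathsf Af\ge\iint\big((c\Lambda-C)\zeta^3f^2-C\zeta|\nabla f|^2\big).
\]
Multiplying $\mathsf Sf$ by $\zeta f$ and integrating by parts gives
\[
\iint\zeta|\nabla f|^2\le C\iint\big(\zeta^3f^2+\zeta^{-1}|\mathsf Sf|^2\big).
\]
The constants here do not depend on $\Lambda$. Taking first $\Lambda$ and then $\tau$ large, we get
\[
\iint|\mathsf Sf+\mathsf Af|^2\ge\iint(\zeta|\nabla f|^2+\zeta^3f^2).
\]
The error $\mathsf Ef$ is absorbed as before.
\end{proof}

\subsubsection{Bound for $\psi$ by its values on the free boundary}

\begin{prop}\label{obs}
Let $0<h\le1$. If $\psi\in C^\infty(\overline D)$ and $P\psi=0$ for $t\in[t',t'+h]$, then
\[
\|\psi\|_{t'}\le e^{C/h^2}\int_{t'}^{t'+h}\!\!\int_{\partial\Omega(t)}|\psi|\,dS\,dt .
\]
\end{prop}

\begin{proof}
Let $\omega$ be any number larger than the integral on the right. We write $\lesssim$ for inequality up to a factor $e^{C/h^2}$. We first prove that, for some $c_0\in(0,1)$,
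\begin{equation}
\|\psi\|_{t'}\lesssim\omega^{c_0}\|\psi\|_{t'+h}^{1-c_0}.\label{interp}
\end{equation}
By homogeneity let $\|\psi\|_{t'+h}=1$. Put $N=\alpha+2$ and $\rho=\omega^{1/(2N)}$. We may assume $2\rho<a_1$, since otherwise \eqref{interp} follows from monotonicity. Let $I_0=[t',t'+h/2]$, and let $I_1,I_2$ be the concentric intervals of lengths $h/4$ and $h/8$. By Lemma \ref{lin}(b), the derivatives of $\psi$ up to order $k=4N+n+1$ are $\lesssim1$ for $t\in I_0$. By the Gagliardo--Nirenberg inequality, the trace of $\psi$ on the free boundary over $I_0$ has $C^{2N}$ norm $\lesssim\omega^{1/2}=\rho^N$.

Use $(t,a,x/|x|)$ as coordinates near the free boundary, and apply $\partial_a^j$ to $P\psi=0$ at $a=0$. This expresses $(j|\nabla a|^2+a_t)\,\partial_a^{j+1}\psi$ through tangential derivatives of order at most two of $\psi,\dots,\partial_a^j\psi$. Since $a_t\ge c$, all derivatives of $\psi$ of order at most $N$ are $\lesssim\rho^N$ on the free boundary. Taylor's formula gives
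\begin{equation}
|\psi|+|\nabla\psi|\lesssim\rho^N+a^N\quad\text{for }t\in I_0.\label{taylor}
\end{equation}

Apply Lemma \ref{carl}(i) to $\chi_1(a)\chi_2(t)\psi$. Here $\chi_1$ is supported in $[\rho,32a_1]$ and equals $1$ on $[2\rho,16a_1]$, while $\chi_2$ is supported in the interior of $I_0$ and equals $1$ within distance $h/16$ of $I_1$. With $c_1=4a_1^{1/4}$, choose $\phi\ge0$ equal to $0$ on $I_1$ and to $2c_1$ on $\supp\chi_2'$. There are three contributions to $e^\Phi P(\chi_1\chi_2\psi)$.
\begin{itemize}
\item The one from $\rho\le a\le2\rho$ is $\lesssim\rho^{N-1-\alpha}=\rho$, by \eqref{taylor}.
\item The one from $16a_1\le a\le32a_1$ is $\lesssim e^{-2c_1\tau}$.
\item The one from $\chi_2'$ is $\lesssim e^{-2c_1\tau}$, because $a^{-\alpha}|\psi|\lesssim1$ for $a\ge\rho$.
\end{itemize}
On the set $\{2\rho\le a\le a_1,\ t\in I_1\}$ we have $e^\Phi\ge e^{-c_1\tau}$. Using \eqref{taylor} where $a<2\rho$, we obtain
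\[
\big\||\psi|+|\nabla\psi|\big\|_{L^2(0<a<a_1,\ t\in I_1)}\lesssim e^{c_1\tau}\rho+e^{-c_1\tau}.
\]
The choice $\tau=Ch^{-2}+(2c_1)^{-1}\log(1/\rho)$ makes this $\lesssim\rho^{1/2}$.

Next apply Lemma \ref{carl}(ii). Now $\chi_1$ vanishes for $a\le a_1/2$ and equals $1$ for $a\ge a_1$, while $\chi_2$ is supported in $I_1$ and equals $1$ within distance $h/32$ of $I_2$. With $c_2=\sup_Be^{\Lambda x_1}$, choose $\phi\ge0$ equal to $0$ on $I_2$ and to $2c_2$ on $\supp\chi_2'$. Then
\[
\|\psi\|_{L^2(a\ge a_1,\ t\in I_2)}\lesssim e^{c_2\tau}\rho^{1/2}+e^{-c_2\tau},
\]
which is $\lesssim\rho^{1/4}$ for $\tau=Ch^{-2}+(4c_2)^{-1}\log(1/\rho)$. Since $|\nabla\psi|\lesssim1$, it follows that $\|\psi\|_t\lesssim\rho^c$ for some $t\in I_2$. By monotonicity this proves \eqref{interp}.

Finally, apply \eqref{interp} on the intervals between the times $s_j=t'+h(1-1/j)$, $j\ge1$. The numbers $y_j=\log_+(\|\psi\|_{s_j}/\omega)$ are bounded and satisfy
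\[
y_j\le Cj^4h^{-2}+(1-c_0)y_{j+1}.
\]
Hence $y_1\le Ch^{-2}\sum_jj^4(1-c_0)^{j-1}\le Ch^{-2}$, which is the assertion.
\end{proof}

We use Lemma \ref{lin} only for $k\le4(\alpha+2)+n+1$, and $\alpha$ does not depend on $K$. We now fix $K$ so large that all the constants above are uniform over $\cR(t_0,\kappa_0)$.

\subsubsection{Bound for the difference after one layer}

\begin{prop}\label{step}
Let $h>0$ be small, $t_0\in[\frac12,1]$ and $\kappa+h\le\kappa_0$. Put
\[
\varepsilon=e^{-1/h^3},\qquad\delta=h^{1/4}.
\]
For every $b\in\cR(t_0,\kappa)$ there is a smooth function $\bar g\ge0$ with the following property. If $u\in\cR(t_0,\kappa)$ and $\|(u-b)(t_0)\|_{-1}\le\varepsilon$, then there is a smooth function $g\ge0$ such that the solutions
\[
\tilde u(t)=S_t(u(0)+g),\qquad\tilde b(t)=S_t(b(0)+\bar g)
\]
belong to $\cR(t_0+4h,\kappa+h)$ and satisfy
\[
\|(\tilde u-\tilde b)(t_0+6h)\|_{-1}\le\varepsilon^{1+\delta}.
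\]
Both $g$ and $\bar g$ are supported in $\{c\le|x|\le R_0\}$, and for every $k$ their $C^k$ norms are at most $C_k\varepsilon^{1-C(k+1)\delta}$.
\end{prop}

\begin{proof}
Let $k_2=3k_1+n+3$, with $k_1$ from \eqref{w2}, and put
\[
\eta=\varepsilon^{1-\delta},\qquad\lambda=\varepsilon^{8\delta},\qquad\ell=\lambda^{k_2+1}.
\]
For any fixed $c$ and $C$, and $h$ small enough, we have $e^{C/h^2}\le\varepsilon^{-\delta}$ and $\eta^c\le\ell\le\lambda\le h^2$. The sets $\Omega(t)$ and the operator $P$ are those of $b$. Put $w_0=(u-b)(t_0)$.

By \eqref{holder}, the pressure of $u(t_0)$ is at most $C\varepsilon^c$ outside $\Omega(t_0)$. Since $u\in\cR(t_0,\kappa)$, this pressure grows linearly away from its own free boundary. So $\supp u(t_0)$ lies within $C\varepsilon^c$ of $\Omega(t_0)$. By \eqref{speed},
\begin{equation}
\supp u(t)\cup\supp b(t)\subset\Omega(t_0+h/4)\quad\text{for }0\le t\le t_0.\label{supp}
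\end{equation}

\emph{Step 1: choice of the layer.} Let $\cA=\Omega(t_0+2h)\setminus\Omega(t_0+h)$. For $F\in C_c^\infty((t_0+4h,\frac32)\times\R^n)$, let $\psi$ be given by Lemma \ref{lin}(a) and \eqref{ext}. For $x\in\Omega(t_0+2h)\setminus\Omega(t_0)$ we have $\psi(t_0,x)=\psi(\vartheta(x),x)$. Proposition \ref{obs} and the coarea formula therefore give
\[
\|\psi\|_{t_0+h}\le e^{C/h^2}\int_\cA|\psi(t_0)| .
\]
By Lemma \ref{lin}(b), the Lipschitz norm of $\psi(t_0)$ on $\Omega(t_0+h/2)$ is at most $Ch^{-C}\|\psi\|_{t_0+h}$. Using a cut-off function, \eqref{speed} and \eqref{supp}, we find
\[
\Big|\int w_0\psi(t_0)\Big|\le\varepsilon e^{C/h^2}\int_\cA|\psi(t_0)|\le\eta\int_\cA|\psi(t_0)| .
\]
By the Hahn--Banach theorem in $L^1(\cA)$, there is a function $\xi$ with $|\xi|\le\eta1_\cA$ such that
\begin{equation}
\int(w_0+\xi)\psi(t_0)=0\quad\text{for every such }F.\label{hb}
\end{equation}
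Let $\bar g$ and $g$ be the mollifications at scale $\ell$ of $\eta1_\cA$ and $\eta1_\cA+\xi$ respectively. They take values in $[0,2\eta]$ and have the stated supports and $C^k$ bounds. The function $\bar g$ does not depend on $u$.

\emph{Step 2: the layer waits for the free boundary.} For $t\le t_0$ we have $S_tg\le2\eta$. By \eqref{fp}, the support of $S_tg$ lies within $\ell+C\eta^{\mu/2}$ of $\cA$, and hence in $\Omega(t_0+3h)\setminus\Omega(t_0+h/2)$. The same holds for $\bar g$. In view of \eqref{supp},
\[
\tilde u(t_0)=u(t_0)+S_{t_0}g,\qquad\tilde b(t_0)=b(t_0)+S_{t_0}\bar g .
\]
So $\tilde u(t_0)$ and $\tilde b(t_0)$ are within $C\eta$ of $b(t_0)$ in the norm $\|\cdot\|_{-1}$. By \eqref{contr}, \eqref{holder} and Lemma \ref{stab}, both solutions belong to $\cR(t_0+4h,\kappa+h)$.

Put $w=\tilde u-\tilde b$. The equation for $S_tg$ gives
\[
\Big|\int(S_{t_0}g-g)\psi(t_0)\Big|\le C\eta^m\|\Delta\psi(t_0)\|_\infty,
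\]
and similarly for $\bar g$. Also $|\int(g-\bar g-\xi)\psi(t_0)|\le C\eta\ell\|\nabla\psi(t_0)\|_\infty$. Together with \eqref{hb} and \eqref{w2}, this yields
\begin{equation}
\Big|\int w(t_0)\psi(t_0)\Big|\le C\eta\ell\|F\|_{C^{k_1}}.\label{init}
\end{equation}

\emph{Step 3: the nonlinear error.} Let $y$ denote $\tilde u$ or $\tilde b$. Testing the equations for $y$ and $b$ with $\psi$, and using \eqref{w2}, we get
\begin{equation}
\iint(y-b)F=-\int(y-b)(t_0)\psi(t_0)-\iint\mathcal B\,\Delta\psi,\label{dual}
\end{equation}
where $\mathcal B=y^m-b^m-mb^{m-1}(y-b)$ and the time integrals run over $[t_0,2]$. We have the pointwise bound
\[
0\le\mathcal B\le C\big[(y^m-b^m)(y-b)\big]^{m/(m+1)}.
\]
Indeed, both sides are homogeneous of degree $m$. When $y+b=1$, the left side is at most $C|y-b|^2$ and the bracket is at least $c|y-b|^2$. By \eqref{contr} and H\"older's inequality,
\[
\iint\mathcal B\le C\eta^{2m/(m+1)}\le C\eta\ell,
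\]
because $2m/(m+1)>1$. Subtracting the two identities \eqref{dual} and using \eqref{init}, we obtain
\begin{equation}
\Big|\iint wF\Big|\le C\eta\ell\|F\|_{C^{k_1}}.\label{weak}
\end{equation}

\emph{Step 4: return to the norm $\|\cdot\|_{-1}$.} Let $\hat v$ be the larger of the pressures of $\tilde u$ and $\tilde b$. Then $\hat vw^2\le C(\tilde u^m-\tilde b^m)w$. By \eqref{contr}, there is $t_1\in[t_0+5h,t_0+6h]$ such that $\int\hat vw^2\le C\eta^2/h$ at time $t_1$. As $w$ is bounded, at this time
\[
\int\hat v^{1-\delta}w^2\le C(\eta^2/h)^{1-\delta}.
\]

Let $\varphi\in H_0^1(B)$ with $\|\nabla\varphi\|_2\le1$, and let $\varphi_\lambda$ be its mollification at scale $\lambda$. Then $\|\varphi-\varphi_\lambda\|_2\le\lambda$ and $\|\nabla(\varphi-\varphi_\lambda)\|_2\le2$. By the trace inequality, the integral of $(\varphi-\varphi_\lambda)^2$ over a level set of either pressure, at any level in $(0,c)$, is at most $C\lambda$. The coarea formula gives
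\[
\int_{\{\hat v>0\}}\hat v^{\delta-1}(\varphi-\varphi_\lambda)^2\le C\lambda/\delta .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}
\Big|\int w(t_1)(\varphi-\varphi_\lambda)\Big|\le Ch^{-1}\lambda^{1/2}\eta^{1-\delta}.\label{high}
\end{equation}

By \eqref{contr} again, $\tilde u^m-\tilde b^m$ has norm at most $C\eta$ in $L^2((t_0,2)\times\R^n)$. Also $\|\Delta\varphi_\lambda\|_2\le C/\lambda$. The equation for $w$ therefore gives
\begin{equation}
\Big|\int(w(t)-w(t_1))\varphi_\lambda\Big|\le C\eta\lambda^{1/2}\quad\text{for }|t-t_1|\le\lambda^3.\label{time}
\end{equation}
In \eqref{weak} take $F=\lambda^{-3}\chi((t-t_1)/\lambda^3)\varphi_\lambda(x)$, where $\chi\in C_c^\infty(-1,1)$ is non-negative with integral one. Then $\|F\|_{C^{k_1}}\le C\lambda^{-k_2}$, so $|\iint wF|\le C\eta\lambda$. Combining this with \eqref{high} and \eqref{time}, we conclude that
\[
\|w(t_1)\|_{-1}\le Ch^{-1}\lambda^{1/2}\eta^{1-\delta}\le Ch^{-1}\varepsilon^{1+2\delta}\le\varepsilon^{1+\delta}.
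\]
By \eqref{contr}, the same bound holds at time $t_0+6h$.
\end{proof}

\subsection{Global results}

\subsubsection{From one layer to infinitely many}

For a large integer $j_0$ and $j\ge j_0$, put
\[
h_j=j^{-2},\quad\varepsilon_j=e^{-j^6},\quad t_j=1-6\sum_{i\ge j}h_i,\quad\kappa_j=h_{j_0}+\sum_{j_0\le i<j}h_i .
\]
We take $j_0$ so large that Lemma \ref{stab} and Proposition \ref{step} apply with $h=h_j$, that $t_*:=t_{j_0}-4h_{j_0}\ge\frac12$, and that
\[
\kappa_j\le\kappa_0,\qquad\varepsilon_j^{1+j^{-1/2}}\le\varepsilon_{j+1}\qquad\text{for all }j\ge j_0.
\]

\begin{lem}\label{start}
If $r_0>0$ is small enough, depending on $j_0$, then every solution $u$ whose datum has mass one and vanishes outside $B_{r_0}$ satisfies
\[
u\in\cR(t_{j_0},\kappa_{j_0}),\qquad\|(u-\cU)(t_{j_0})\|_{-1}\le\varepsilon_{j_0}/2.
\]
\end{lem}

\begin{proof}
Let $\Omega_*(t)$ be the positivity set of $\cU(t)$. By \eqref{growth}, we can fix $t'\in(0,\frac12)$ such that $\supp u(t')\subset\Omega_*(t_*)$ for all small $r_0$.

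The semigroup $S_t$ is a contraction for the quadratic Wasserstein distance, by Otto \cite{O}. So $u(t)$ and $\cU(t)$ are at Wasserstein distance at most $r_0$. By the H\"older bound, $u-\cU\to0$ as $r_0\to0$, uniformly on $[t',2]\times\R^n$ and uniformly in the datum. This gives the second assertion.

Applying \eqref{fp} on $[t',t_*]$, we also find $\supp u(t_*)\subset\Omega_*(t_*+3h_{j_0})$ for small $r_0$. The first assertion now follows from Lemma \ref{stab} with $b=\cU$.
\end{proof}

Fix one solution $b_{j_0}$ as in Lemma \ref{start}. Proposition \ref{step} defines successively functions $\bar g_j$ and solutions
\[
b_{j+1}(t)=S_t(b_j(0)+\bar g_j),\qquad b_j\in\cR(t_j,\kappa_j).
\]
Now let $u_0\ge0$ be any datum of mass one vanishing outside $B_{r_0}$, and put $u_{j_0}(t)=S_tu_0$. By Lemma \ref{start}, Proposition \ref{step} and induction, we obtain functions $g_j$ and solutions $u_{j+1}(t)=S_t(u_j(0)+g_j)$ such that
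\[
u_j\in\cR(t_j,\kappa_j),\qquad\|(u_j-b_j)(t_j)\|_{-1}\le\varepsilon_j .
\]

The series $g=\sum_jg_j$ and $\bar g=\sum_j\bar g_j$ converge in every $C^k$, because $h_j^{1/4}\to0$. Their sums are smooth, non-negative and supported in $\{c\le|x|\le R_0\}$. If $j_0$ is large, then $\|g\|_1+\|g\|_\infty\le\epsilon$. We may also assume that $r_0<c$.

Since $t_j<1$, identity \eqref{contr} gives $\|(u_j-b_j)(1)\|_{-1}\le\varepsilon_j$. Letting $j\to\infty$ and using the $L^1$ contraction, we arrive at
\begin{equation}
S_1(u_0+g)=S_1(b_{j_0}(0)+\bar g).\label{merge}
\end{equation}
The right side does not depend on $u_0$. The functions $V$ associated with the $b_j$ are within $\kappa_0$ of $V_*$ in $C^3$. Along a subsequence their values at time $1$ converge locally in $C^2$. So the pressure of the right side of \eqref{merge} is the positive part of a uniformly concave $C^2$ function.

\subsubsection{Scaling}

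If $u$ solves \eqref{pme}, then so does $T^{-n\beta}u(t/T,xT^{-\beta})$. This transformation preserves mass, and for $T\ge1$ it does not increase the supremum norm. When $T\ge1$ and $T^\beta r_0\ge R$, it turns \eqref{merge} into Theorem \ref{main}.

Apply Theorem \ref{main} to two different smooth data. The resulting functions $u_0+g$ are smooth and compactly supported, they differ in $B_R$, and their solutions agree from time $T$ on. The transformations
\[
u\mapsto(L^2/s)^{1/\mu}\,u(t/s,x/L),\qquad s,L>0,
\]
allow us to prescribe this time arbitrarily. They also allow us to make the data, and the supports of the solutions up to that time, as small as we wish.

After a translation, such a pair stays inside any given bounded domain until the two solutions have merged. It therefore satisfies both the Dirichlet and the Neumann condition up to that time. Finally, let $f\in C_c^\infty(\R^n)$ be non-negative, and add to it the two members of a small pair placed far from $\supp S_Tf$. The supports remain disjoint up to time $T$, so the two resulting solutions agree from time $T$ on. This proves Corollary \ref{cor}.

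\end{document}
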